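\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\cone}{\mathrm{c}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Minimal maps on manifolds]{Minimal non-invertible maps on manifolds and a converse to the Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a self-map of a compact manifold, which factors up to homotopy through a simply connected complex of roughly half the dimension or less, is homotopic to a minimal map if and only if all its iterates have Lefschetz number zero. We also show that every compact connected manifold of dimension at least three with positive first Betti number admits a minimal non-invertible map. We determine which closed orientable $4$-manifolds, which $3$-manifolds with boundary, and which closed smooth simply connected $6$-manifolds admit minimal maps. In particular, there are closed manifolds that admit minimal maps but no minimal homeomorphisms.
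\end{abstract}
\maketitle

\section{Introduction}
A continuous self-map of a compact metric space is \emph{minimal} if every forward orbit is dense. The study of spaces that carry non-invertible minimal maps goes back to a question of Auslander. The circle carries none \cite{AuK}, while Boro\'nski, Kennedy, Liu and Oprocha constructed one on the pseudo-circle \cite{BKLO}. For compact connected surfaces the picture is complete. Blokh, Oversteegen and Tymchatyn proved that only the torus and the Klein bottle admit minimal maps, and that these maps are monotone \cite{BOT}. Both surfaces carry non-invertible examples \cite{KST1}, \cite{ST}. In higher dimensions much less is known.

\begin{question}[see \cite{KST2}]\label{q1}
Which manifolds admit minimal maps?
\end{question}

Minimal non-invertible maps on manifolds have been obtained from minimal flows \cite{BCO}, as skew products \cite{DM}, and from arbitrary minimal homeomorphisms in dimension at least two \cite{BK}. A minimal homeomorphism can exist only if the boundary is empty and, by Fuller's theorem \cite{Fu}, the Euler characteristic is zero. There are continua that admit minimal maps and no minimal homeomorphisms \cite{BKS}, which suggests the following.

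\begin{question}\label{q2}
Does every closed manifold that admits a minimal map admit a minimal homeomorphism?
\end{question}

For maps, the classical obstruction is weaker than Fuller's. A minimal map $f$ of a manifold has no periodic points, so the Lefschetz numbers $L(f^p)$ vanish for all $p\geq1$. Our main result says that, in a simply connected stable range, there is no other obstruction, even within a prescribed homotopy class.

Unless we say otherwise, a \emph{manifold} is a compact connected topological manifold, possibly with boundary. We allow the dimension to be $\infty$, by which we mean a Hilbert cube manifold.

\begin{theorem}\label{main}
Let $X$ be a manifold of dimension $n\leq\infty$. Suppose that $h\colon X\to X$ factors up to homotopy through a finite simply connected complex of dimension $k$, where $n\geq\max\{2k+3,13\}$. Then $h$ is homotopic to a minimal map if and only if $L(h^p)=0$ for all $p\geq1$. If $n<\infty$, the minimal map can be chosen non-invertible.
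\end{theorem}

The hypothesis holds for every self-map of a simply connected Hilbert cube manifold. It also holds for every self-map of $M\times[0,1]^l$, if $M$ is simply connected and $l$ is large. In particular, such a product admits a minimal map if and only if $M$ has a self-map all of whose iterates have Lefschetz number zero.

When the homotopy class comes from a circle action, two spare dimensions are enough.

\begin{theorem}\label{betti}
Let $X$ be a manifold of finite dimension $n\geq3$. Then $X$ admits a minimal non-invertible map in each of the following cases.
\begin{enumerate}
\item The first Betti number $b_1(X)$ is positive.
\item $X$ is smooth and retracts onto a closed connected smooth submanifold of its interior, of codimension at least two, which carries a free smooth circle action.
\end{enumerate}
\end{theorem}

By \cite{BOT}, the first statement is false for $n=2$. Theorem~\ref{betti} answers Question~\ref{q1} in several classes of manifolds.

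\begin{cor}\label{classification}
\begin{enumerate}
\item A closed orientable $4$-manifold admits a minimal map if and only if $b_1>0$.
\item A $3$-manifold with non-empty boundary admits a minimal map if and only if $b_1>0$.
\item A closed smooth simply connected $6$-manifold admits a minimal map if and only if $b_3>0$.
\end{enumerate}
A manifold in one of these classes either admits a minimal non-invertible map, or each of its self-maps has a periodic point.
\end{cor}

It also answers Question~\ref{q2} in the negative, and shows that the monotonicity theorem of \cite{BOT} is special to surfaces.

\begin{cor}\label{nohomeo}
In every even dimension $n\geq4$ there is a closed manifold that admits a minimal map but no minimal homeomorphism. For every $n\geq3$ the $n$-torus admits a minimal map that is not monotone.
\end{cor}

For instance, a product of two surfaces of genus two admits a minimal map, although every homeomorphism of it has a periodic point.

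Let us comment on the method. In \cite{BKLO} and \cite{BK} an orbit of a minimal homeomorphism is blown up, and half of it is then collapsed. In our situation there may be no minimal homeomorphism to begin with. We start from a map with nowhere dense image, all of whose orbits fall into a small invariant subspace, and alternate two perturbations. The first drags the unique minimal set through a given open set $U$. The second spreads the orbits of points near the minimal set over the whole manifold, while all orbits keep visiting $U$. The next perturbation of the first kind can then be made very small.

Several ideas are borrowed. Treating one open set at a time and passing to a limit is the scheme of Anosov--Katok \cite{AK} and Fathi--Herman \cite{FH}; see also \cite{GW}, and \cite{DPS} for minimal homeomorphisms in some non-trivial homotopy classes. Modifications that commute with the map along a long orbit segment are characteristic of the Denjoy--Rees technique \cite{BCL}. For Theorem~\ref{main} we pair cells in the manner of Asimov's round handles \cite{As}, with the help of Almkvist's theorem on the $K$-theory of endomorphisms \cite{Al}. The closest earlier converse to the Lefschetz theorem for iterates that we know of is due to Jezierski \cite{Je}, and concerns the removal of periodic points of a fixed period.

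We do not claim that the dimension bound in Theorem~\ref{main} is optimal. The method does not apply to maps of non-zero degree on closed manifolds.

\section{Preliminaries and Basic Constructions}

\subsection{Notation in Topology and Dynamics}
All maps are continuous. Throughout, $X$ is a manifold of dimension $3\leq n\leq\infty$. We give it a convex metric $\rho$ (see \cite{Bi}), so that any two points are joined by a geodesic. We also write $\rho$ for the uniform distance between maps and for the least distance between compact sets. A map into $X$ is \emph{thin} if its image is nowhere dense.

The \emph{tracks} of a homotopy $H$ are the sets $H(\{x\}\times[0,1])$. We often use the following property of a compact ANR $Z$. Two sufficiently close maps into $Z$ are joined by a homotopy with tracks as small as we please, which is stationary wherever the two maps agree.

A \emph{$\delta$-chain} of $f$ is a sequence $(x_i)$ with $\rho(f(x_i),x_{i+1})<\delta$ for all $i$. We call $f$ \emph{$\delta$-transitive} if there is a $\delta$-chain of positive length from any point to any point. A set is \emph{$\delta$-dense} if it meets every open ball of radius $\delta$.

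\subsection{General Position}
Call a compact set $Z\subset X$ \emph{$d$-tame} if every map $[0,1]^d\to X$ is a uniform limit of maps into $X\setminus Z$. The following facts are standard.

\begin{lemma}\label{gp}
Let $P$ be a finite-dimensional compact metric space, let $P_0\subset P$ be closed and possibly empty, and let $u\colon P\to X$ be a map.
\begin{enumerate}[(a)]
\item If $\dim P<n$ and $u(P_0)$ is nowhere dense, then $u$ is a uniform limit of thin maps that agree with $u$ on $P_0$.
\item Suppose that $\dim P\leq d$, that $n\geq2d+1$, and that $u|_{P_0}$ is an embedding with $d$-tame image. Then $u$ is a uniform limit of embeddings with $d$-tame image that agree with $u$ on $P_0$.
\item Let $Z\subset X$ be compact, of finite dimension at most $n-2$. Then every path $\gamma$ with $\gamma(0)\in Z$ is a uniform limit of injective paths $\gamma'$ with $\gamma'(0)=\gamma(0)$ and $\gamma'((0,1])\cap Z=\emptyset$.
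\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b) we use Baire's theorem in the space of maps that agree with $u$ on $P_0$.

(a) Such maps have no stable values \cite[Chapter VI]{HW}. Hence those that miss a given interior point outside $u(P_0)$ form an open dense set. Apply this to a countable dense set of points.

(b) The manifold $X$ has the disjoint $d$-cells property (compare \cite[\S24]{Da}). So there is a dense sequence of maps $[0,1]^d\to X$ whose images $Z_i$ are pairwise disjoint and miss $u(P_0)$. Each $Z_i$ is then $d$-tame. Given disjoint compact sets $A,B\subset P\setminus P_0$, it is an open and dense condition that the image of $A$ miss the image of $B$, the set $u(P_0)$, and a given $Z_i$. Countably many of these conditions give an embedding that misses every $Z_i$.

(c) The set $Z$ is nowhere dense and separates no connected open set \cite[Chapter IV]{HW}. So $\gamma|_{(0,1]}$ can be moved off $Z$, by amounts tending to zero at $0$. Since $n\geq3$, it can then be made injective in the same way.
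\end{proof}

\subsection{Models}
Our construction starts from a system of the following kind.

\begin{definition}
A \emph{model} $(Y,g,C)$ consists of a finite-dimensional compact connected ANR $Y$, a map $g\colon Y\to Y$, and an infinite minimal set $C\subset Y$, such that the following hold.
\begin{enumerate}
\item[$\mathbf{M_1}$.] $g^{-1}(C)=C$ and $g|_C$ is injective.
\item[$\mathbf{M_2}$.] Every orbit accumulates at a point of $C$, and hence at all points of $C$.
\item[$\mathbf{M_3}$.] Let $\beta_0$ be a path in $Y$ starting at $c\in C$, and let $\eta>0$. Then there are paths $\beta_1,\dots,\beta_l$ in $Y$ such that $\beta_i$ starts at $g^i(c)$, the path $\beta_{i+1}$ is uniformly $\eta$-close to $g\beta_i$, and $\beta_l$ is constant.
\end{enumerate}
\end{definition}

\begin{lemma}\label{rigid}
Let $Y$ be a closed smooth manifold with a free smooth circle action. Then there is a model $(Y,g,Y)$ with $g$ homotopic to the identity.
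\end{lemma}

\begin{proof}
Consider all smooth conjugates of elements of the action, and take their closure in the diffeomorphism group. By \cite{FH}, minimal diffeomorphisms are residual in this closure. Periodic ones are dense in it, so a generic element also satisfies $g^{q_i}\to\id$ uniformly for some $q_i\to\infty$. Take $g$ with both properties. If $Y$ is the circle, an irrational rotation will do.

Only $\mathbf{M_3}$ needs proof. Put $\beta_i(t)=g^i\beta_0(s_it)$. Here $s_i$ decreases from $1$ to $0$ in small steps, and changes only at times $i$ at which $g^i$ is close to the identity.
\end{proof}

Let $d=\dim Y$. We work in one of two settings, and define \emph{admissible} embeddings $Y\to X$ accordingly.
\begin{enumerate}
\item[(T)] $n\geq2d+1$. Admissible embeddings are those with $d$-tame image.
\item[(S)] $X$ is smooth, $Y$ is a closed smooth manifold, and $d+2\leq n<\infty$. Admissible embeddings are smooth embeddings into the interior of $X$.
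\end{enumerate}
In both settings $1\leq d\leq n-2$.

\subsection{Two Local Modifications}
The first modification changes a map near a subset, and keeps control of its image.

\begin{lemma}\label{modify}
Let $f\colon X\to X$, let $K\subsetneq X$ be a compact ANR, and let $H\colon K\times[0,1]\to X$ satisfy $H_0=f|_K$. For every $\sigma>0$ there are maps $f',q\colon X\to X$ with $f'\simeq f$ and $\rho(q,\id)<\sigma$, such that the following hold.
\begin{enumerate}
\item $f'=f$ outside the $\sigma$-neighborhood of $K$.
\item $f'|_K=H_1$, and $f'$ maps a neighborhood of $K$ into $H_1(K)$.
\item For each $x$, either $f'(x)=f(q(x))$, or $q(x)\in K$ and $f'(x)$ lies on the track of $q(x)$.
\end{enumerate}
In particular, $f'$ is thin if $f$ and $H$ are. If $K$ is a point, the $f'$-image of its $\sigma$-neighborhood contains the whole track.
\end{lemma}

\begin{proof}
On a small neighborhood of $K$, the inclusion is joined to a retraction onto $K$ by a homotopy with small tracks. Cut this homotopy off. We obtain a map $q\simeq\id$ which is $\sigma$-close to the identity, equals the identity outside the $\sigma$-neighborhood of $K$, and retracts a smaller open neighborhood $O\neq X$ onto $K$. Let $\lambda\colon X\to[0,1]$ have support in $O$ and equal $1$ near $K$. Put $f'(x)=H(q(x),\lambda(x))$ on $O$, and $f'=fq$ elsewhere. For the last claim, note that $\lambda(O)=[0,1]$ because $X$ is connected.
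\end{proof}

The second modification pushes an embedding along given paths.

\begin{lemma}\label{finger}
Let $j\colon Y\to X$ be admissible. Let $c_i\in Y$ be finitely many distinct points, let $\gamma_i$ be paths in $X$ with $\gamma_i(0)=j(c_i)$, and let $\sigma>0$. Then there are disjoint open sets $V_i\ni c_i$ with $\diam j(V_i)<\sigma$ and with the following property.

For any functions $t_i\colon Y\to[0,1]$ with $\supp t_i\subset V_i$, there is a homotopy $j_s$ from $j$ to an admissible embedding $j_1$, stationary outside $\bigcup V_i$, such that
\[
\rho\big(j_s(y),\gamma_i([0,1])\big)<\sigma,\qquad \rho\big(j_1(y),\gamma_i(t_i(y))\big)<\sigma
\]
for all $y\in V_i$ and $s\in[0,1]$.
\end{lemma}

\begin{proof}
In setting (T), choose $V_i$ so that $j(V_i)$ lies in a set of diameter less than $\sigma/2$ which is convex in a chart. By a linear homotopy supported in $V_i$, move all of $\supp t_i$ to the point $j(c_i)$. Next slide the image of each $y\in\supp t_i$ along $\gamma_i$, up to $\gamma_i(t_i(y))$. Finally apply Lemma~\ref{gp}(b) with $P_0=Y\setminus\bigcup V_i$.

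In setting (S), approximate the $\gamma_i$ by disjoint smoothly embedded arcs in the interior of $X$. We may assume that they meet $j(Y)$ only at their initial points, and are not tangent to it there. They are integral curves of a smooth flow $\Phi$ supported in the interior. For small $V_i$, the map $(y,s)\mapsto\Phi_s(j(y))$ embeds $\bigcup\overline{V_i}\times[0,1]$ close to these arcs, and meets $j(Y)$ only for $s=0$. On $V_i$ put $j_s(y)=\Phi_{s\tilde t_i(y)}(j(y))$, where $\tilde t_i$ is a smooth approximation of $t_i$ supported in $V_i$.
\end{proof}

\section{Minimal maps from models}

This section is devoted to the following statement.

\begin{theorem}\label{engine}
Let $(Y,g,C)$ be a model and let $j\colon Y\to X$ be an admissible embedding, in setting {\rm(T)} or {\rm(S)}. Suppose that $u\colon X\to Y$ satisfies $uj\simeq g$. Then $ju$ is homotopic to a minimal map of $X$ which is a uniform limit of thin maps.
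\end{theorem}

Here is the plan. In Section~\ref{s:stages} we describe the approximating maps. Suppose that a short path starts on $C$, and that the orbit of its other end visits an open set $U$. In Section~\ref{s:collapse} we arrange that an iterate collapses this path. In Section~\ref{s:move} we push $C$ along the iterates of the path into $U$. In Section~\ref{s:spread} we produce such paths at a much smaller scale, and in Section~\ref{s:limit} we pass to the limit.

\subsection{Stages}\label{s:stages}
\begin{definition}
A \emph{stage} is a pair $(f,j)$, where $f\colon X\to X$ is thin and $j\colon Y\to X$ is admissible, such that
\begin{enumerate}
\item $fj=jg$,
\item $f$ maps a neighborhood of $j(Y)$ into $j(Y)$,
\item every orbit of $f$ enters $j(Y)$.
\end{enumerate}
\end{definition}

When a stage is given, we identify $Y$ with $j(Y)$. We denote by $W$ an open neighborhood of $Y$ with $f(W)\subset Y$. By compactness, there is $N$ with $f^N(X)\subset Y$. By $\mathbf{M_2}$, every orbit of $f$ accumulates at all points of $C$.

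Call $x_0,x_1,\dots$ an \emph{$\eta$-sequence} if each $x_{k+1}$ is at distance less than $\eta$ from $Y\cup\{f(x_k)\}$. We shall use the following observation.
\begin{itemize}
\item[$(*)$] For every $r>0$ there is $\eta>0$ such that every $\eta$-sequence satisfies $\rho(x_k,Y)<r$ for $k\geq N$.
\end{itemize}
Indeed, as $\eta\to0$, any limit $x_0,\dots,x_N$ of $\eta$-sequences satisfies $x_{k+1}\in Y\cup\{f(x_k)\}$ for all $k<N$. Hence $x_N\in Y$.

From now on, maps of $X$ are changed only by means of Lemma~\ref{modify}, so their homotopy class is preserved.

\subsection{Collapsing a Path}\label{s:collapse}

\begin{lemma}\label{collapse}
Let $(f,j)$ be a stage and let $U$ be open. Let $\gamma$ be a path with $\gamma(0)\in C$ and $f^m(\gamma(1))\in U$. For every $\eps>0$ there are a stage $(f',j)$ and a path $\gamma'$ such that
\[
\rho(f,f')<\eps,\quad \rho(\gamma,\gamma')<\eps,\quad \gamma'(0)=\gamma(0),\quad (f')^m(\gamma'(1))\in U,
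\]
and $(f')^M\gamma'$ is constant for some $M$.
\end{lemma}

\begin{proof}
Put $c_i=g^i(\gamma(0))$. These points are distinct. Call a homotopy of paths \emph{inner} if each of its tracks is either a point, or a subset of $Y$ of diameter less than $\eps/3$. Fix $\kappa>0$ such that any two $\kappa$-close paths in $Y$ are joined by an inner homotopy, stationary where they agree. Fix $r_0>0$ such that $W$ contains the $2r_0$-neighborhood of $Y$.

By Lemma~\ref{gp}(c), there is an injective path $\gamma_0$ with $\rho(\gamma_0,\gamma)<\eps$ and $f^m(\gamma_0(1))\in U$, which meets $Y$ only at $\gamma_0(0)=c_0$. Choose $\eta_0\in(0,\eps/3)$ so small that
\begin{itemize}
\item every $2\eta_0$-sequence satisfies $\rho(x_k,Y)<r_0$ for $k\geq N$;
\item every $\eta_0$-chain with $x_0=\gamma_0(1)$ satisfies $x_m\in U$;
\item $f$ sends $\eta_0$-close points to $\kappa/2$-close points.
\end{itemize}

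\smallskip
\emph{Step 1. A chain of arcs.} We construct paths $\gamma_1,\dots,\gamma_M$ and $\tau_1,\dots,\tau_M$, and numbers $0=a_0<\dots<a_M<1$ and $\eta_0\geq\dots\geq\eta_M>0$. We require that $\gamma_M\equiv c_M$, and that the following hold for $0\leq i<M$.
\begin{enumerate}[(i)]
\item $\gamma_i$ equals $c_i$ on $[0,a_i]$ and maps $[a_i,1]$ homeomorphically onto an arc $J_i$. These arcs are pairwise disjoint, and $J_i\cap Y=\{c_i\}$.
\item $\tau_{i+1}$ equals $c_{i+1}$ on $[0,a_{i+1}]$. It is obtained from $f\gamma_i$ by an inner homotopy, stationary on $[0,a_i]$.
\item Put $L_i=\gamma_i([a_{i+1},1])$. Every $2\eta_{i+1}$-sequence satisfies $\rho(x_k,Y)<\rho(L_i,Y)/2$ for $k\geq N$.
\item $\gamma_{i+1}$ is obtained from $\tau_{i+1}$ by a thin homotopy, stationary on $[0,a_{i+1}]$, whose tracks have diameter less than $\eta_{i+1}$.
\end{enumerate}

Once $a_{i+1}$ and $\tau_{i+1}$ are chosen, $(*)$ provides $\eta_{i+1}$. Lemma~\ref{gp}(c), with $Z=Y\cup J_0\cup\dots\cup J_i$, then provides $\gamma_{i+1}$. The path $\tau_{i+1}$ lies in $Y\cup f(X)$, so the homotopy in (iv) can be made thin by Lemma~\ref{gp}(a). For fixed $t$ the points $\gamma_i(t)$ form an $\eta_0$-sequence, so $\gamma_i$ lies in $W$ for $i\geq N$. It remains to choose the $a_i$ and $\tau_i$.

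Let $i_0=\max\{m,N\}$. For $i\leq i_0$, choose $a_i<a_{i+1}<a'<a''<1$ so that $f\gamma_i([0,a''])$ is a subset of $Y$ of diameter less than $\eps/3$. Obtain $\tau_{i+1}$ by reparametrizing $f\gamma_i$ within $[a_i,a'']$, so that it becomes constant on $[0,a']$. Then (ii) holds. Moreover $\tau_{i+1}(1)=f\gamma_i(1)$, and therefore $\gamma_m(1)\in U$.

The path $\tau_{i_0+1}$ lies in $Y$, and is constant on an interval $[0,a']$ with $a'>a_{i_0+1}$. Apply $\mathbf{M_3}$ to its restriction to $[a',1]$. We get paths $\tau_{i_0+2},\dots,\tau_M$ in $Y$, with $\tau_i=c_i$ on $[0,a']$, with $\rho(g\tau_i,\tau_{i+1})<\kappa/2$, and with $\tau_M$ constant. Choose the remaining $a_i$ below $a'$. For $i>i_0$ the path $f\gamma_i$ lies in $Y$ and is $\kappa$-close to $\tau_{i+1}$, so (ii) holds again. At the last step take $\gamma_M=\tau_M$.

\smallskip
\emph{Step 2. The new map.} The set $K=Y\cup J_0\cup\dots\cup J_{M-1}$ is an ANR. Define a homotopy $H$ of $f|_K$ as follows. It is stationary on $Y$, and on $J_i$ it runs through the homotopy in (ii) and then the one in (iv). It is thin. Apply Lemma~\ref{modify} with $\sigma$ so small that
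\[
\sigma<r_0,\qquad \sigma<\tfrac12\min_i\rho(L_i,Y),\qquad \rho(fq,f)<\eta_M.
\]
The resulting thin map satisfies $f'|_Y=g$, $f'\gamma_i=\gamma_{i+1}$ and $\rho(f,f')<\eps$. Put $\gamma'=\gamma_0$.

\smallskip
\emph{Step 3. The pair $(f',j)$ is a stage.} Let $L=\bigcup L_i$. On $K\setminus L$, each track of $H$ is a point or lies in $Y$. Hence
\begin{equation}\label{falls}
q(x)\in W\setminus L\quad\Longrightarrow\quad f'(x)\in Y.
\end{equation}
In particular, $f'$ maps the $\sigma$-neighborhood of $Y$ into $Y$.

The distance from $f'(x)$ to $Y\cup\{f(x)\}$ is less than $2\eta_{i+1}$ if $q(x)\in L_i$, and less than $\eta_M$ if $q(x)\notin L$. Thus every orbit $(x_k)$ of $f'$ is a $2\eta_1$-sequence. By (iii), $q(x_k)\notin L_0$ for large $k$. From then on the orbit is a $2\eta_2$-sequence, so eventually $q(x_k)\notin L_1$ as well. Continuing in this way, we find that $q(x_k)\notin L$ for large $k$. We also have $q(x_k)\in W$ for $k\geq N$. By \eqref{falls}, the orbit enters $Y$.
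\end{proof}

\subsection{Moving the Minimal Set}\label{s:move}

\begin{lemma}\label{move}
Let $(f,j)$ be a stage and let $U$ be open. Let $\gamma$ be a path of diameter less than $\delta$, such that $\gamma(0)\in C$, $f^m(\gamma(1))\in U$, and $f^M\gamma$ is constant. Then there is a stage $(f',j')$ with $\rho(f,f')<\delta$ and $j'(C)\cap U\neq\emptyset$.
\end{lemma}

\begin{proof}
We may assume that $M>m$. Since $g|_C$ is a homeomorphism, we can put $c_i=g^i(\gamma(0))$ for $i\geq-1$. For $i\geq0$ let $\gamma_i=f^i\gamma$, and let $J_i$ be its image. Let $J_{-1}=\{c_{-1}\}$. The sets $J_i$ are pairwise disjoint, because $f^{M+1}$ sends them to distinct points. Working backwards, choose open sets $A_i\supset J_i$, for $-1\leq i\leq M+1$, with disjoint closures and such that
\[
f(\overline{A_i})\subset A_{i+1}\ \text{ for }i\leq M,\qquad \overline{A_M}\subset W,\qquad \diam A_0<\delta.
\]

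\smallskip
\emph{Step 1. The new embedding.} Apply Lemma~\ref{finger} to the points $c_i$ and paths $\gamma_i$, for $0\leq i<M$, with a small $\sigma$. Take $t_M\colon Y\to[0,1]$ with $t_M(c_M)=1$, and put $t_i=t_M\circ g^{M-i}$. By $\mathbf{M_1}$, we have $\supp t_i\subset V_i$ for $0\leq i<M$ if the support of $t_M$ is small enough. We obtain a homotopy $j_s$, and put $j'=j_1$. Since $t_m(c_m)=1$, the point $j'(c_m)$ lies in $U$ when $\sigma$ is small.

\smallskip
\emph{Step 2. A homotopy from $fj'$ to $j'g$.} With $V_{-1}=V_M=\emptyset$, put
\[
E_i=\overline{V_i}\cup g^{-1}(\overline{V_{i+1}}),\qquad -1\leq i<M.
\]
By $\mathbf{M_1}$, the set $E_i$ shrinks to $c_i$ as $\sigma\to0$. So we may assume that $E_i$ and $j'(E_i)$ lie in $A_i$. The maps $fj'$ and $j'g$ agree outside $\bigcup E_i$, and hence also on the frontier of each $E_i$ in $Y$.

Let $0\leq i<M$ and $y\in E_i$. We have $f\gamma_i=\gamma_{i+1}$ and $t_{i+1}\circ g=t_i$. Therefore both $fj'(y)$ and $j'g(y)$ are close to $\gamma_{i+1}(t_i(y))$, uniformly as $\sigma\to0$. On $E_i$ we join the two maps by a homotopy with small tracks in $A_{i+1}$, stationary where they agree.

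For $y\in E_{-1}$ we have $fj'(y)=j(g(y))$, and we use the homotopy $s\mapsto j_s(g(y))$. Its tracks lie in $A_0$, and it is stationary on the frontier of $E_{-1}$.

Together these give a homotopy $H$ from $fj'$ to $j'g$. It is stationary outside $\bigcup E_i$, it maps $E_i\times[0,1]$ into $A_{i+1}$, and its tracks have diameter less than $\delta$. Since $d+1<n$, Lemma~\ref{gp}(a) lets us make it thin while keeping these properties.

\smallskip
\emph{Step 3. The new map.} Regard $H$ as a homotopy on $K=j'(Y)$, and apply Lemma~\ref{modify} with a parameter much smaller than all previous choices. We get a thin map $f'$ with $\rho(f,f')<\delta$ and $f'j'=j'g$, which sends a neighborhood of $K$ into $K$. Put $A=\bigcup_{i<M}A_i$. Then
\[
f'(A_i)\subset A_{i+1}\ \text{ for }i\leq M,\qquad f'=fq\ \text{ outside }A,\qquad q(A_M)\subset W.
\]

It remains to check that every orbit of $f'$ enters $K$. Note that $Y\setminus A\subset K$. An orbit that meets $A$ later reaches $A_M$, and its next point lies in $Y\cap A_{M+1}\subset K$. An orbit that never meets $A$ is an orbit of $fq$. As $q$ is very close to the identity, $(*)$ shows that it contains a point $x$ with $q(x)\in W$. Its next point lies in $Y\setminus A$.
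\end{proof}

\subsection{Spreading the Orbits}\label{s:spread}
Call a stage $(f,j)$ \emph{$\delta$-spreading} if, for some $c\in j(C)$, the set $\bigcup_{k\geq1}f^k(B(c,\delta))$ is $\delta$-dense. In this case $f$ is $\delta$-transitive, because every orbit accumulates at $c$.

In the next lemma it is essential that $r$ does not depend on $\delta'$.

\begin{lemma}\label{spread}
Let $(f,j)$ be a stage, where $f$ is $\delta$-transitive, and let $U$ be an open set that meets $C$. Then there is $r>0$ with the following property. For every $\delta'>0$ there is a $\delta'$-spreading stage $(f',j)$ such that $\rho(f,f')\leq2\delta$ and every infinite $r$-chain of $f'$ meets $U$.
\end{lemma}

\begin{proof}
\emph{Step 1. The choice of $r$.} Fix $c\in C\cap U$. Take a $\delta$-chain $c=b_0,b_1,\dots,b_l$ such that $\{b_1,\dots,b_l\}$ is $\delta$-dense. After a small perturbation, the points $b_1,\dots,b_l$ are distinct and lie outside $Y\cup f(X)$. For $0\leq i<l$ put
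\[
O_i=B(b_{i+1},\delta)\setminus\{b_k : 1\leq k\leq l,\ k\neq i+1\}.
\]
These sets are open and connected, and they cover $X$. Choose connected open sets $\Omega_i$ that still cover $X$, such that $\overline{\Omega_i}\subset O_i$ and $f(b_i),b_{i+1}\in\Omega_i$.

For $1\leq k<l$, the point $b_k$ lies outside the compact set
\[
F_k=Y\cup f(X)\cup\bigcup_{i\neq k-1}\overline{\Omega_i}.
\]
Choose disjoint closed balls $B_k$ centered at these points, with
\[
B_k\subset\Omega_{k-1}\setminus F_k,\qquad f(B_k)\subset\Omega_k.
\]
Every orbit of $f$ meets $U$. By compactness, there is $r>0$ such that every infinite $r$-chain of $f$ meets $U$. We also require that $r<\rho(B_k,F_k)$ for all $k$.

\smallskip
\emph{Step 2. The new map.} Let $\delta'>0$. For $k=l-1,\dots,1$, in this order, we modify the map inside $B_k$. Choose a finite set $T_k\subset\Omega_k$ which is $\delta'$-dense in $\Omega_k$. If $k<l-1$, include in $T_k$ a subset of $B_{k+1}$ that the modified map sends onto $T_{k+1}$. Choose a thin path $\lambda_k$ in $\Omega_k$ that starts at $f(b_k)$ and passes through $T_k$. Apply Lemma~\ref{modify} with $K=\{b_k\}$ and $H=\lambda_k$. For small $\sigma$ the map changes only in $B_k$, and the new image of $B_k$ contains $T_k$ and lies in $\Omega_k$.

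Choose $T_0\subset\Omega_0$ by the same rule, and a thin path $\lambda_0$ in $\Omega_0$ through it. Let $Z$ be the union of $Y$, $f(X)$ and all the paths $\lambda_k$. It is nowhere dense, so we can pick a point
\[
b\in\big(U\cap B(c,\delta')\cap f^{-1}(\Omega_0)\big)\setminus\Big(Z\cup\bigcup_{k\geq1}B_k\Big).
\]
Prolong $\lambda_0$ by a thin path in $\Omega_0\setminus\{b\}$, so that it starts at $f(b)$. Let $B_0$ be a closed ball about $b$ that lies in the displayed open set and misses the prolonged path. Modify the map inside $B_0$ as before, and call the result $f'$.

\smallskip
\emph{Step 3. Verification.} The map $f'$ is thin and equals $f$ near $Y$. We have $\rho(f,f')\leq2\delta$, because $\diam\Omega_k\leq2\delta$. Also $(f')^{k+1}(B_0)\supset T_k$ for all $k$, and $\bigcup T_k$ is $\delta'$-dense.

For $k\geq1$, the map $f'$ sends the complement of $B_{k-1}$ into $F_k$. Therefore
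\begin{equation}\label{funnel}
\rho(f'(x),B_k)<r\quad\Longrightarrow\quad x\in B_{k-1}.
\end{equation}
Consider an infinite $r$-chain of $f'$ that avoids $B_0$. By \eqref{funnel}, it avoids all the balls $B_k$ from time $l$ on. Its tail is then an $r$-chain of $f$, and so meets $U$. Since $B_0\subset U$, it follows that every infinite $r$-chain of $f'$ meets $U$.

Finally, $f'(X)$ misses $B_0$. By \eqref{funnel} again, every orbit of $f'$ is eventually an orbit of $f$, and so enters $Y$. Thus $(f',j)$ is a $\delta'$-spreading stage.
\end{proof}

\subsection{Passing to the Limit}\label{s:limit}

\begin{proof}[Proof of Theorem~\ref{engine}]
By the homotopy extension property, we may assume that $uj=g$. Then $(ju,j)$ is a stage. Let $U_1,U_2,\dots$ be a base of non-empty open sets of $X$. We construct $\delta_k$-spreading stages $(f_k,j_k)$, where $\delta_k$ is so small that $U_k$ contains an open ball of radius $\delta_k$. The first one is given by Lemma~\ref{spread}, applied to $(ju,j)$ with $U=X$ and $\delta>\diam X$.

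Suppose that $(f_k,j_k)$ is given. There are $c\in j_k(C)$ and $y\in B(c,\delta_k)$ such that the orbit of $y$ meets $U_k$. Apply Lemma~\ref{collapse} to a geodesic from $c$ to $y$, with a small $\eps$, and then apply Lemma~\ref{move}. We get a stage $(\tilde f_k,j_{k+1})$ with
\[
\rho(\tilde f_k,f_k)<2\delta_k,\qquad j_{k+1}(C)\cap U_k\neq\emptyset.
\]
Since $f_k$ is $\delta_k$-transitive, $\tilde f_k$ is $3\delta_k$-transitive. Apply Lemma~\ref{spread} with $U=U_k$, and let $r_k$ be the number it provides. Choose $\delta_{k+1}<\min\{\delta_k/2,r_k/16\}$, small enough for $U_{k+1}$. The lemma gives a $\delta_{k+1}$-spreading stage $(f_{k+1},j_{k+1})$ with $\rho(f_{k+1},f_k)<8\delta_k$, such that every infinite $r_k$-chain of $f_{k+1}$ meets $U_k$.

The thin maps $f_k$ converge uniformly to a map $f\simeq ju$, and
\[
\rho(f,f_{k+1})\leq16\delta_{k+1}<r_k.
\]
So every orbit of $f$ is an $r_k$-chain of $f_{k+1}$, and meets $U_k$. This holds for all $k$, and hence $f$ is minimal.
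\end{proof}

\section{Models for maps with vanishing Lefschetz numbers}

In this section we construct the models needed for Theorem~\ref{main}.

\begin{theorem}\label{models}
Let $K$ be a finite simply connected complex of dimension at most $d$, where $d\geq5$. Suppose that $\chi(K)=0$, and that $h\colon K\to K$ satisfies $L(h^p)=0$ for all $p\geq1$. Then there are a model $(Y,g,C)$ with $\dim Y\leq d+1$, and a homotopy equivalence $e\colon Y\to K$ with $eg\simeq he$.
\end{theorem}

\subsection{Round Complexes}
Let $\Sb=\mathbb R/\Z$, and let $R_\alpha$ be the rotation by $\alpha$. For a pointed space $W$, the reduced cone $\cone W$ is obtained from $W\times[0,1]$ by collapsing $(W\times\{0\})\cup(\{*\}\times[0,1])$. We identify $W$ with $W\times\{1\}$.

A \emph{round complex} is the last term $Y$ of a finite sequence $\Sb=Y_0\subset Y_1\subset\cdots$, in which
\[
Y_i=Y_{i-1}\cup_{\varphi_i}(\Sb\times\cone W_i),\qquad \varphi_i\colon\Sb\times W_i\to Y_{i-1},\qquad \varphi_i(\theta,*)=\theta.
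\]
Here each $W_i$ is a finite wedge of spheres of positive dimension. A round complex is a compact connected ANR. Write
\[
\Phi_i\colon(\Sb\times\cone W_i,\Sb\times W_i)\to(Y_i,Y_{i-1})
\]
for the characteristic maps.

A map $g\colon Y\to Y$ is \emph{round} if it fixes $\Sb$ pointwise, maps each $Y_i$ into itself, and satisfies the following condition. For each $i$ there is a pointed map $w_i\colon W_i\to W_i$ such that
\[
g\Phi_i\simeq\Phi_i\circ(\id\times\cone w_i)
\]
as maps of pairs, relative to $\Sb\times\{*\}$.

\begin{lemma}\label{round}
If $g\colon Y\to Y$ is round, then there is a model on $Y\times[0,1]$ whose map is homotopic to $g\times\id$.
\end{lemma}

\begin{proof}
\emph{Step 1. A normal form.} Fix an irrational $\alpha$. We deform $g$, through maps that restrict to rotations of $\Sb$, into a map $G$ with $G|_\Sb=R_\alpha$ such that, for every $i$,
\begin{equation}\label{normal}
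\begin{aligned}
G\Phi_i(\theta,x,\tau)&=\Phi_i(\theta+\alpha,w_i(x),2\tau)&&\text{for }\tau\leq\tfrac12,\\
G\Phi_i(\theta,x,\tau)&\in Y_{i-1}&&\text{for }\tau\geq\tfrac12.
\end{aligned}
\end{equation}
Suppose that this has been done on $Y_{i-1}$. Extend the deformation over $Y_i$, and let $g'$ be its final map. Compose the deformation with $\Phi_i$ and compensate for the rotation in the $\Sb$-factor. Since $g$ is round, we obtain a homotopy of pairs $u_s$ from $\Phi_i\circ(R_\alpha\times\cone w_i)$ to $g'\Phi_i$, relative to $\Sb\times\{*\}$. Put
\[
v_s(\theta,x,\tau)=
\begin{cases}
u_s\big(\theta,x,2\tau/(1+s)\big),&\tau\leq(1+s)/2,\\
u_{2\tau-1}(\theta,x,1),&\tau\geq(1+s)/2.
\end{cases}
\]
This homotopy is stationary on $\Sb\times W_i$, and $v_1=g'\Phi_i$. Setting $G\Phi_i=v_0$ gives \eqref{normal}.

By \eqref{normal}, each orbit in $Y_i$ enters $Y_{i-1}$. Hence every orbit enters $\Sb$.

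\smallskip
\emph{Step 2. The triple $(Y,G,\Sb)$ satisfies $\mathbf{M_3}$.} Let $\beta$ be a path in $Y_i$ that starts on $\Sb$. For small $\eps>0$ put
\[
Q=Y_{i-1}\cup\Phi_i(\Sb\times W_i\times[\eps,1]).
\]
The map $\Phi_i$ is injective on the product of $\Sb$ with the subcone $\{\tau\leq\eps\}$. So each excursion of $\beta$ outside $Q$ has the form $\Phi_i(\theta(t),z(t))$, where $z$ is a path in this subcone. The endpoints of $z$ lie in $W_i\times\{\eps\}$, except possibly at $t=1$.

Replace $z$ by a path in $W_i\times\{\eps\}$ with the same endpoints, or by a constant path in the exceptional case. The space $W_i$ is path connected and locally path connected. So, if there are infinitely many excursions, the diameters of the replacements can be made to tend to zero. We get a path in $Q$ with the same initial point as $\beta$, and it converges to $\beta$ as $\eps\to0$.

An iterate of $G$ maps $Q$ into $Y_{i-1}$. Thus, by iterating and making arbitrarily small changes, we can bring any path into $\Sb$. There $G$ is a rotation, and we finish as in Lemma~\ref{rigid}.

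\smallskip
\emph{Step 3. Condition $\mathbf{M_1}$.} Let $\mu\colon Y\to[0,1]$ vanish exactly on $\Sb$. Put
\[
\hat G(y,s)=\big(G(y),(s+\mu(y))/2\big),\qquad C=\Sb\times\{0\}.
\]
Then $\hat G^{-1}(C)=C$, so $\mathbf{M_1}$ holds. Over $\Sb$ the second coordinate is halved at each step. Hence $\mathbf{M_2}$ and $\mathbf{M_3}$ for $\hat G$ follow from Steps 1 and 2.
\end{proof}

\subsection{Attaching Cells in Pairs}
In the rest of this section, a \emph{system} $(Z,z)$ is a pointed finite complex with a pointed self-map. Two systems are \emph{equivalent} if a pointed homotopy equivalence intertwines their maps up to pointed homotopy. We often omit the map from the notation.

Fix $d\geq5$. Call $(Z,z)$ \emph{realizable} if there are a round complex $Y$ of dimension at most $d$, a round map $g$, and a homotopy equivalence $e\colon Y\to Z$, such that $e(\Sb)=*$ and $eg\simeq ze$ relative to $\Sb$. This depends only on the equivalence class of the system.

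For example, $(S^3,\id)$ is realizable. Indeed, attaching $\Sb\times\cone\Sb$ to $\Sb$ by $(\theta,x)\mapsto\theta+x$ gives a $3$-sphere, in which $\Sb$ is null-homotopic.

We say that $(Z',z')$ arises from $(Z,z)$ by \emph{coning off} $(V,v)$ if $Z'=Z\cup_\psi\cone V$ for a pointed map $\psi$, the map $z'$ extends $z$, and
\[
z'\Psi\simeq\Psi\circ\cone v
\]
as pointed maps of pairs. Here $\Psi\colon(\cone V,V)\to(Z',Z)$ is the characteristic map. Up to equivalence of the result, we may replace $\psi$ by a homotopic map, and $(V,v)$ by an equivalent system.

A \emph{lattice} is a finitely generated free abelian group with an endomorphism. For a lattice $F$ and $k\geq2$, let $S(F,k)$ be a wedge of $k$-spheres with a map that induces $F$ on $H_k$. This system is unique up to equivalence, and we may take it to be a suspension. Put
\[
P(F,k)=S(F,k)\vee S(F,k+1).
\]

\begin{lemma}\label{attach}
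Let $Z$ be a realizable system and let $F$ be a lattice.
\begin{enumerate}[(a)]
\item If $2\leq k\leq d-1$, then $Z\vee P(F,k)$ is realizable.
\item If $2\leq k\leq d-2$, then every system arising from $Z$ by coning off $P(F,k)$ is realizable.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be a wedge of spheres of dimension between $1$ and $d-2$, with a pointed self-map $w$. Consider the system
\[
\Sb_+\wedge W=(\Sb\times W)/(\Sb\times\{*\})
\]
with the map $\id\wedge w$. We first show that any $(Z',z')$ obtained from $(Z,z)$ by coning off this system is realizable.

We can write $Z'=Z\cup_\psi(\Sb\times\cone W)$, where $\psi\colon\Sb\times W\to Z$ is constant on $\Sb\times\{*\}$. Let $(Y,g,e)$ realize $Z$. Since $e$ is a homotopy equivalence, there is $\varphi\colon\Sb\times W\to Y$ with $\varphi(\theta,*)=\theta$ and $e\varphi\simeq\psi$ relative to $\Sb\times\{*\}$. We may assume that $\psi=e\varphi$.

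Let $Y'=Y\cup_\varphi(\Sb\times\cone W)$, with characteristic map $\Phi$. Extend $e$ to $e'\colon Y'\to Z'$ by $e'\Phi=\Psi$. By the gluing lemma, $e'$ is a homotopy equivalence of pairs $(Y',Y)\to(Z',Z)$.

Extend the homotopy from $ze$ to $eg$ to a homotopy from $z'e'$ to a map $u\colon Y'\to Z'$. Then $u|_Y=e'g$. Since $e'$ is a homotopy equivalence, $g$ extends to a map $g'\colon Y'\to Y'$ with $e'g'\simeq u$ relative to $Y$. Thus $e'g'\simeq z'e'$ as maps of pairs, relative to $\Sb$. Consequently
\[
e'g'\Phi\simeq z'\Psi\simeq\Psi\circ(\id\times\cone w)=e'\Phi\circ(\id\times\cone w)
\]
as maps of pairs, relative to $\Sb\times\{*\}$. We may cancel the equivalence $e'$. So $g'$ is round, and $(Y',g',e')$ realizes $Z'$.

Now $\Sigma\Sb_+\simeq S^1\vee S^2$, and $S(F,k)$ is a suspension. Hence $\Sb_+\wedge S(F,k)$ is equivalent to $P(F,k)$, and (b) follows by taking $W=S(F,k)$. For (a), take $W$ with $\Sigma W=S(F,k)$, and let $\psi$ be constant.
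\end{proof}

\subsection{Cancellation}
We need one algebraic fact.

\begin{lemma}\label{heller}
Let $A$ and $B$ be lattices with the same characteristic polynomial. Then there are lattices $D,E,E'$ and exact sequences of lattices
\[
0\to E\to A\oplus D\to E'\to0,\qquad 0\to E\to B\oplus D\to E'\to0.
\]
\end{lemma}

\begin{proof}
Form the Grothendieck group of lattices with respect to short exact sequences. Almkvist's theorem \cite{Al} states that the class of a lattice $(F,a)$ in this group is determined by the rank of $F$ and the polynomial $\det(1+ta)$. So $[A]=[B]$.

The rest is an argument of Heller \cite{He}. By the defining relations, there are exact sequences $0\to U_1\to U_2\to U_3\to0$ and $0\to V_1\to V_2\to V_3\to0$ such that
\[
A\oplus U_1\oplus U_3\oplus V_2\cong B\oplus U_2\oplus V_1\oplus V_3.
\]
Let $D$ be this lattice, let $E=U_1\oplus V_1$, and let $E'=A\oplus B\oplus U_3\oplus V_3$. The right-hand description of $D$ gives the first sequence, and the left-hand one gives the second.
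\end{proof}

\begin{proof}[Proof of Theorem~\ref{models}]
By Lemma~\ref{round}, it suffices to show that $(K,h)$ is realizable. We may assume that $K$ has one vertex and no edges \cite[Proposition 4C.1]{Ha}, and that $h$ is cellular. Let $F_k$ be the lattice of cellular $k$-chains. By the Hopf trace formula, the hypotheses say that
\begin{equation}\label{balanced}
\bigoplus_{k\text{ even}}F_k\quad\text{and}\quad\bigoplus_{k\text{ odd}}F_k\quad\text{have the same characteristic polynomial.}
\end{equation}
The skeleton $K^2$ is $S(F_2,2)$. For $k\geq3$, the relative Hurewicz theorem gives $\pi_k(K^k,K^{k-1})=F_k$. So $K^k$ arises from $K^{k-1}$ by coning off $S(F_k,k-1)$. We argue by induction on the dimension of $K$.

Suppose first that $\dim K\leq3$. Put $A=F_0\oplus F_2$ and $B=F_3$. We start from the realizable system $(S^3,\id)=S(F_0,3)$, and apply Lemma~\ref{attach} five times.
\begin{enumerate}
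\item Take the wedge with $P(F_2,2)$. This gives $K^2\vee S(A,3)$.
\item Cone off $P(F_3,2)$, using the attaching map of the $3$-cells on the first summand and the constant map on the second. This gives $K\vee S(A,3)\vee S(B,4)$.
\item By \eqref{balanced}, Lemma~\ref{heller} applies to $A$ and $B$. Take the wedge with $P(D,3)$. This gives $K\vee S(A\oplus D,3)\vee S(B\oplus D,4)$.
\item The sequences of Lemma~\ref{heller} split as sequences of groups. So we may assume that the last two summands contain invariant subwedges $S(E,3)$ and $S(E,4)$. Cone off their union $P(E,3)$. The result is equivalent to $K\vee P(E',3)$.
\item Cone off $P(E',3)$. The result is equivalent to $K$.
\end{enumerate}

Now let $k=\dim K\geq4$. Consider the system $Z=K^{k-1}\vee S(F_k,k-2)$. It has smaller dimension, has one vertex and no edges, and satisfies \eqref{balanced}. So it is realizable. Cone off
\[
P(F_k,k-2)=S(F_k,k-2)\vee S(F_k,k-1),
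\]
using the inclusion on the first summand and the attaching map of the $k$-cells of $K$ on the second. The result is $K\vee\cone S(F_k,k-2)$, which is equivalent to $K$. It is realizable by Lemma~\ref{attach}(b).
\end{proof}

\section{Proofs of the Main Theorems}

First observe that, for $n<\infty$, the map provided by Theorem~\ref{engine} is non-invertible. Indeed, by a local degree argument, every map close enough to a homeomorphism of $X$ has an image with non-empty interior. So a homeomorphism is never a uniform limit of thin maps.

\begin{proof}[Proof of Theorem~\ref{main}]
Necessity follows from the Lefschetz fixed point theorem for compact ANRs.

For sufficiency, write $h\simeq ba$, where $a\colon X\to K_0$ and $b\colon K_0\to X$, and where $K_0$ is a finite simply connected complex of dimension $k$. Then $L((ab)^p)=L(h^p)=0$ for all $p\geq1$.

Wedge $K_0$ with spheres of dimension $2$ or $3$ to obtain a complex $K$ with $\chi(K)=0$. Let $\iota\colon K_0\to K$ be the inclusion, and let $\pi\colon K\to K_0$ collapse the new spheres. All iterates of $\iota ab\pi$ have Lefschetz number zero. Theorem~\ref{models} gives a model $(Y,g,C)$ with $\dim Y\leq\max\{k,5\}+1$, and a homotopy equivalence $e\colon Y\to K$ with $eg\simeq\iota ab\pi e$.

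We have $n\geq2\dim Y+1$. By Lemma~\ref{gp}(b), the map $b\pi e$ is homotopic to an embedding $j$ which is admissible in setting (T). Let $\bar e$ be a homotopy inverse of $e$, and put $u=\bar e\iota a$. Then $uj\simeq g$ and $ju\simeq ba\simeq h$. Theorem~\ref{engine} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{betti}]
Suppose that $b_1(X)>0$. Then there are maps $u\colon X\to\Sb$ and $j\colon\Sb\to X$ such that $uj$ has degree one. Since $n\geq3$, we may take $j$ to be admissible in setting (T). Apply Theorem~\ref{engine}, with an irrational rotation as the model.

In the second case, let $j$ be the inclusion of the submanifold and let $u$ be the retraction. Apply Theorem~\ref{engine} in setting (S), with the model from Lemma~\ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{classification}]
Suppose that the indicated Betti number is zero. In all three cases the rational homology is then concentrated in even degrees. This follows from Poincar\'e duality in cases (1) and (3), and from $H_3=0$ in case (2). For any self-map $f$, the number $L(f^p)$ is therefore the sum of the $p$-th powers of the eigenvalues of $f_*$. One eigenvalue equals $1$, so by Newton's identities these sums cannot all vanish. Hence $f$ has a periodic point.

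Suppose that the Betti number is positive. Cases (1) and (2) follow from Theorem~\ref{betti}(1). In case (3), Wall's splitting theorem \cite[Theorem 1]{Wa} says that the manifold is a connected sum of copies of $S^3\times S^3$ and a manifold with finite $H_3$. Since $b_3>0$, at least one copy occurs. The manifold therefore retracts onto a smoothly embedded $3$-sphere, and Theorem~\ref{betti}(2) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nohomeo}]
For even $n\geq4$, the connected sum of two copies of $S^1\times S^{n-1}$ has $b_1=2$ and Euler characteristic $-2$. It admits a minimal map by Theorem~\ref{betti}. By \cite{Fu}, each of its homeomorphisms has a periodic point.

On the $n$-torus, the minimal map from the proof of Theorem~\ref{betti}(1) factors through the circle up to homotopy. So it is not injective on first cohomology. By the Vietoris--Begle theorem, every monotone surjection of compact metric spaces is injective on first \v Cech cohomology. Hence this map is not monotone.
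\end{proof}

\end{document}
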